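\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}

\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\newcommand{\norm}[1]{{\left\|{#1}\right\|}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Integer distance sets in three-dimensional space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-collinear subset of $\R^3$ of diameter $R$, all of whose distances are integers, has at most $R^{C/\log\log R}$ points. This is optimal up to the value of $C$. It shows that the least diameter of such a set with $n$ points is $n^{\Theta(\log\log n)}$. The planar case is due to Greenfeld, Iliopoulou and Peluse, while in space only polynomial lower bounds seem to have been known.

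The proof combines finite dimensional approximation and a volume bound for codes with a study, through Lie's line-sphere correspondence, of the curves on which the squared distance is a square. In every dimension we obtain a covering theorem and the lower bound $n^{4-o(1)}$ for the diameter.
\end{abstract}

\maketitle

\section{Introduction}

A subset of $\R^d$ is an \emph{integer distance set} if the distance between any two of its points is an integer. Such sets abound on a line. Off a line, the conditions soon outnumber the degrees of freedom, and one expects these sets to be very sparse. See \cite[Section 5.11]{BMP} for the history of the subject and its open problems. The first result in this direction dates from 1945, \cite{AE,Er}.

\begin{theorem}[The Anning-Erd\H{o}s Theorem]\label{th:AE}
Every infinite integer distance set in $\R^d$ is contained in a line.
\end{theorem}

Non-collinear examples of any finite size exist, so a quantitative form of Theorem \ref{th:AE} has to involve the diameter. For $n>d$, let $\Delta_d(n)$ be the least diameter of an integer distance set with $n$ points whose affine span is $\R^d$. To determine the growth of $\Delta_d(n)$ is the \emph{minimum diameter problem}. Constructions based on integers with many divisors, see \cite{AE,HKM}, give
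\begin{equation}\label{eq:upper}
\Delta_d(n)\leq n^{C\log\log n}.
\end{equation}
In the plane, the best lower bound was for a long time linear in $n$, \cite{So}. The gap was closed in \cite{GIP}.

\begin{theorem}[Greenfeld-Iliopoulou-Peluse]\label{th:GIP}
Let $A\subset\R^2$ be an integer distance set of diameter at most $R$, with $R$ large. All but $(\log R)^C$ points of $A$ lie on one line or circle. If $A$ is not collinear, then $|A|\leq R^{C/\log\log R}$.
\end{theorem}

For $d\geq3$ the problem has remained open. The lower bounds that we know of, see \cite{Ka,No}, are powers of $n$ with exponent less than one. One new difficulty concerns curves. In the plane, lines and circles are the only irreducible algebraic curves that carry infinite sets with rational distances, \cite{SZ}. In higher dimensions this is no longer so. Qiu \cite{Qi} has constructed infinite rational distance sets in affine general position in every dimension, and Example \ref{ex:trefoil} below exhibits a space curve that carries one.

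Let us mention some related work. Conditional results on rational distance sets are proved in \cite{ABT}, and a recent geometric treatment of Theorem \ref{th:AE} is given in \cite{Ep}. The case $d=3$ is also a question on orthonormal sequences. The mean of $e^{i\pi a\cdot x}$ over the unit sphere $S^2$ is $\sin(\pi|a|)/(\pi|a|)$. Hence $\{e^{i\pi a\cdot x}\}_{a\in A}$ is orthonormal in $L^2(S^2)$ exactly when $A\subset\R^3$ is an integer distance set. For the corresponding question on the solid ball, see \cite{BKKP,Za}.

\subsection*{Overview and main results}
The main result of this paper settles the minimum diameter problem in space, up to the constant in the exponent:
$$
n^{c\log\log n}\leq\Delta_3(n)\leq n^{C\log\log n}.
$$
For $d\geq4$ we do not reach the order in \eqref{eq:upper}. There we prove that $\Delta_d(n)\geq n^4/(\log n)^C$.

Our approximation argument resembles the method that Jaming and Powell \cite{JP} used to make Shapiro's finiteness theorems for orthonormal sequences quantitative. They observe that vectors which are far from each other, and close to a fixed finite dimensional space, project to a code in that space. The size of the code is then limited, for instance by comparing volumes. In our setting the separation comes from integrality instead of orthogonality, and Taylor polynomials replace the prolate spheroidal wave functions. In this form the argument is a relative of Siegel's lemma and of the determinant method of Bombieri and Pila \cite{BP}. We apply it to products of distances to about $\log\log R$ fixed points. The idea of adjoining that many square roots, so as to force the set onto curves, comes from \cite{GIP}.

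Section \ref{sec:cover} is valid in every dimension. Its main result is in Section \ref{sec:coverthm}, where we cover an integer distance set by a polylogarithmic number of points and \emph{exceptional} curves. Sections \ref{sec:codes} and \ref{sec:approx} contain the bound for codes and the approximation argument. Sections \ref{sec:var} and \ref{sec:exc} show that this argument applies to every variety other than an exceptional curve.

Section \ref{sec:space} deals with the exceptional curves. The main result is in Section \ref{sec:main}. Section \ref{sec:lie} recalls Lie's correspondence, which is used in Section \ref{sec:class} to show that exceptional curves in space are rational and have degree at most ten. Section \ref{sec:count} counts integer points on such curves. Section \ref{sec:high} gives the extension to higher dimensions.

Unless otherwise stated, $C$, $c$ and the implied constants are positive, depend only on $d\geq2$, and may change from line to line. The set $A\subset\R^d$ is always an integer distance set of diameter \emph{at most} $R$, so we may and do assume that $R$ is large in terms of $d$.

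\section{Finite dimensional approximation and the Covering Theorem}\label{sec:cover}

\subsection{Codes in normed spaces}\label{sec:codes}

The following statement resembles the projection argument and the volume bound of \cite[Sections 3.1 and 3.2]{JP}.

\begin{proposition}\label{prop:code}
Let $E$ be an $r$-dimensional subspace of a real normed space. Let $f_1,\ldots,f_M$ be vectors of norm at most $H$, each within distance $1/(2M)$ of $E$. If the $2^M$ sums $\sum_{i\in J}f_i$, $J\subset\{1,\ldots,M\}$, are at mutual distance at least $1$, then
$$
2^M\leq(4MH+3)^r.
$$
\end{proposition}

\begin{proof}
Choose $g_i\in E$ with $\norm{f_i-g_i}\leq1/(2M)$ and set $w_J=\sum_{i\in J}g_i$. Each index occurs at most once in a difference $w_J-w_{J'}$. Hence the $w_J$ are at mutual distance at least $1/2$. Their norms are at most $MH+1/2$. The open balls in $E$ with centers $w_J$ and radius $1/4$ are thus disjoint and lie in a ball of radius $MH+3/4$. Comparing volumes gives the result.
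\end{proof}

\subsection{Approximating products of distances}\label{sec:approx}

From now on $m$ is the least integer with $2^m\geq(\log R)^{d+2}$. In particular $m=O(\log\log R)$.

\begin{lemma}\label{lem:relation}
Let $b_1,\ldots,b_m\in A$, and for $I\subset\{1,\ldots,m\}$ set $f_I(x)=\prod_{i\in I}|x-b_i|$. Then $A\setminus\{b_1,\ldots,b_m\}$ is a union of $O(m\log R)$ sets, on each of which there is a relation
$$
\sum_Ic_If_I=0
$$
with coefficients $c_I\in\{-1,0,1\}$ that are not all zero.
\end{lemma}

\begin{proof}
Let $\rho(x)=\min_i|x-b_i|$. Sort the points $a\in A\setminus\{b_1,\ldots,b_m\}$ according to a nearest $b_i$ and to the integer $j$ with $2^j\leq\rho(a)<2^{j+1}$. This gives $O(m\log R)$ groups. A maximal $2^{j-1}$-separated subset of a group has at most $9^d$ points. It is therefore enough to find a relation on a set of the form
$$
S=\{a\in A:\ |a-z|\leq\rho(z)/2\},\qquad z\in A,\quad\rho(z)>0.
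$$

Let $h\in\R^d$ with $|h|\leq\rho(z)/2$. For real $t$ one has
$$
|z+th-b_i|^2=|z-b_i|^2(1-\alpha_it)(1-\overline{\alpha_i}t),\qquad|\alpha_i|=\frac{|h|}{|z-b_i|}\leq\frac12.
$$
So $t\mapsto f_I(z+th)$ extends holomorphically to $|t|<2$, where it is bounded by $(2R)^m$. By Cauchy's inequalities, $f_I$ differs on $S$ from its Taylor polynomial of degree $n$ at $z$ by at most $(2R)^m2^{-n}$. For $n=\lceil m\log_2(4R)\rceil+1$ this error is at most $2^{-m-1}$.

We apply Proposition \ref{prop:code} in $\ell^\infty(S)$ to the $M=2^m$ functions $f_I$, with $H=R^m$ and with $E$ the space of restrictions of polynomials of degree at most $n$. Here $r\leq(n+1)^d$, so
$$
r\log_2(4MH+3)=O\bigl((m\log R)^{d+1}\bigr)<M.
$$
The conclusion of the proposition fails, and so two of the subset sums are at distance less than $1$. They are integer valued on $S$, hence equal. Their difference is the required relation.
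\end{proof}

For $x\in\C^d$ write $q(x)=x_1^2+\cdots+x_d^2$, and set $Q_b(x)=q(x-b)$.

\begin{definition}
Let $V\subset\C^d$ be an irreducible variety. Points $b_1,\ldots,b_m\in\R^d$ are \emph{independent on $V$} if no product $\prod_{i\in I}Q_{b_i}$ with $I\neq\emptyset$ is a square in the function field $\C(V)$.
\end{definition}

\begin{proposition}\label{prop:cut}
If $A$ contains $m$ points that are independent on $V$, then there is a polynomial of degree at most $(\log R)^{d+4}$ that vanishes on $A$ but not identically on $V$.
\end{proposition}

\begin{proof}
Let $b_1,\ldots,b_m$ be these points. Take one of the sets $S$ given by Lemma \ref{lem:relation}, with its coefficients $c_I$, and form
$$
\prod_{\epsilon\in\{-1,1\}^m}\ \sum_Ic_I\prod_{i\in I}\epsilon_iy_i.
$$
This polynomial is even in each $y_i$. Substituting $Q_{b_i}(x)$ for $y_i^2$ gives a polynomial $P_S(x)$ of degree at most $m2^m$, which vanishes on $S$.

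By independence and Kummer theory, the $2^m$ products $\prod_{i\in I}\sqrt{Q_{b_i}}$ are linearly independent over $\C(V)$. Each factor above is therefore nonzero in the field that they generate, and $P_S$ does not vanish identically on $V$. The product of all the $P_S$ and all the $Q_{b_i}$ has degree $O(m^22^m\log R)$, and is the polynomial we want.
\end{proof}

\subsection{Varieties of dimension at least two}\label{sec:var}

The \emph{total degree} of a finite family of irreducible varieties is the sum of their degrees. A point has degree one. We use two standard facts about an irreducible variety $V\subset\C^d$ of degree $D$.
\begin{itemize}
\item If $W$ is irreducible, then the components of $V\cap W$ have total degree at most $D\deg W$. This is B\'ezout's inequality, \cite[Example 12.3.1]{Fu}.
\item The singular points of $V$ are zeros of a polynomial of degree less than $D$ that does not vanish identically on $V$. To see this, project $V$ finitely and birationally onto a hypersurface and take a partial derivative of its equation.
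\end{itemize}
We write $\overline V$ for the complex conjugate of $V$.

\begin{lemma}\label{lem:dim2}
Let $V=\overline V$ be irreducible of dimension at least two. Any $m$ distinct smooth real points of $V$ are independent on $V$.
\end{lemma}

\begin{proof}
Suppose that $\prod_{i\in I}Q_{b_i}=f^2$ in $\C(V)$, and let $b=b_j$ for some $j\in I$. The local ring of $V$ at $b$ is integrally closed, so it contains $f$. Hence the lowest order term of the product at $b$ is a square in the ring of polynomials on the tangent space $T_bV$.

For $i\neq j$ we have $Q_{b_i}(b)>0$. The lowest order term is thus a nonzero multiple of the restriction of $q$ to $T_bV$. As $T_bV$ is spanned by real vectors, this quadratic form has rank $\dim V\geq2$. It is not a square, a contradiction.
\end{proof}

\subsection{Exceptional curves}\label{sec:exc}

By a \emph{real curve} we mean an irreducible curve $V\subset\C^d$ with infinitely many real points. Let $X$ be its smooth projective model and $g$ the genus of $X$. The map $x\mapsto[1:x:q(x)]$ extends to a morphism $\xi:X\to\P^{d+1}$ that is birational onto its image. Put $L=\xi^*\mathcal O(1)$ and $\delta=\deg L$. Then
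$$
\deg V\leq\delta\leq2\deg V\quad\mbox{and}\quad g\leq(\delta-1)(\delta-2)/2.
$$

On $\C^{d+2}$ consider the bilinear form
$$
B\bigl((s,x,t),(s',x',t')\bigr)=st'+s't-2x\cdot x'.
$$
The curve $\xi(X)$ lies on the quadric of null vectors of $B$. Moreover
$$
Q(x,y)=B\bigl(\xi(x),\xi(y)\bigr)
$$
is a symmetric section of $L\boxtimes L$ on $X\times X$, which extends the function $q(x-y)$. Let $U\subset\C^{d+2}$ be the linear span of $\xi(X)$, and $U^\perp$ its orthogonal complement for $B$.

\begin{lemma}\label{lem:basic}
The form $B$ is nondegenerate on $U$ and on $U^\perp$. For every $x\in X$, the section $Q(x,\cdot)$ is nonzero and determines $\xi(x)$. Finally, $Q$ vanishes to order exactly two along the diagonal.
\end{lemma}

\begin{proof}
On $\R^{d+2}$ the form $B$ has signature $(1,d+1)$. The space $U$ is spanned by real vectors. If $x\neq y$ are real points of $V$, then $w=(1,x,q(x))+(1,y,q(y))\in U$ satisfies $B(w,w)=2|x-y|^2>0$. So $B$ is negative definite on the real vectors of $U^\perp$. This proves the first assertion, and the second follows from it. For the third, note that $q(x(s)-x(t))\sim|x'(s)|^2(s-t)^2$ along a smooth real arc of $V$.
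\end{proof}

In particular $\delta\geq2$, and the zero divisor of $Q$ has no component of the form $\{x\}\times X$ or $X\times\{y\}$.

\begin{definition}
A real curve is \emph{exceptional} if every component of the zero divisor of $Q$ has even multiplicity.
\end{definition}

\begin{example}\label{ex:trefoil}
Lines and circles are exceptional. For them $\delta=2$, and the divisor of $Q$ is twice the diagonal. Next, consider the trefoil $\gamma(\theta)=(2e^{2i\theta},e^{3i\theta})$, which lies on a sphere in $\R^4$. With $u=(\theta-\theta')/2$,
$$
|\gamma(\theta)-\gamma(\theta')|^2=16\sin^22u+4\sin^23u=4(2\sin u+\sin3u)^2.
$$
This gives an exceptional curve with $\delta=6$. Its points with $\cos(\theta/2)$ and $\sin(\theta/2)$ rational are at rational distances from each other. Inversion with center $\gamma(0)$ preserves both properties and carries the curve into $\R^3$, where it lies on no plane and on no sphere. Compare \cite{Qi}.
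\end{example}

\begin{lemma}\label{lem:dim1}
Let $V$ be a real curve that is not exceptional. Any set of more than $2\delta^3+m\delta^2$ smooth real points of $V$ contains $m$ points that are independent on $V$.
\end{lemma}

\begin{proof}
Let $Y\subset X\times X$ be the zero set of $Q$, taken with its reduced structure. Both projections $Y\to X$ have degree at most $\delta$. The Castelnuovo-Severi inequality \cite[Exercise V.1.9]{Ha} gives $Y\cdot Y\leq2\delta^2$.

Differentiating local equations of $Y$ in the second variable defines a section on $Y$ of $\mathcal O(Y)\otimes\mathrm{pr}_2^*K_X$. It does not vanish identically on any component, so it has at most $2\delta^2+2g\delta\leq2\delta^3$ zeros. Thus, for all but $2\delta^3$ points $b\in X$, the curve $\{b\}\times X$ meets $Y$ transversally at smooth points. For such $b$, the orders of the zeros of $Q(b,\cdot)$ are the multiplicities of the components of the divisor of $Q$. One of them is odd.

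We choose the points one at a time. Suppose that $b_1,\ldots,b_{i-1}$ have been chosen, with $i\leq m$. Let $Z\subset X$ consist of the zeros of the first coordinate of $\xi$ and the zeros of $Q(b_j,\cdot)$ for $j<i$. Then $|Z|\leq m\delta$, and each point of $Z$ is a zero of $Q(b,\cdot)$ for at most $\delta$ values of $b$. We can therefore choose $b_i$ in the given set so that $Q(b_i,\cdot)$ has a zero $y_i\notin Z$ of odd order. At $y_i$ the function $Q_{b_i}$ has odd order, while $Q_{b_j}$ has order zero for $j<i$. A product $\prod_{j\in I}Q_{b_j}$ with $\max I=i$ has odd order at $y_i$, so it is not a square.
\end{proof}

\subsection{The Covering Theorem}\label{sec:coverthm}

\begin{theorem}[Covering Theorem]\label{th:cover}
An integer distance set $A\subset\R^d$ of diameter at most $R$ is covered by a family of points and exceptional curves of total degree at most $(\log R)^C$.
\end{theorem}

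\begin{proof}
Let $V$ be an irreducible variety of positive dimension and degree $D$ that is not an exceptional curve. We claim that $A\cap V$ is covered by proper irreducible subvarieties of $V$ of total degree $O(D^3(\log R)^{d+4})$.

If $V\neq\overline V$, take the components of $V\cap\overline V$, which have total degree at most $D^2$.

If $V=\overline V$ and $A$ contains at most $16D^3+4mD^2$ smooth points of $V$, take these points together with a hypersurface section of total degree at most $D^2$ that contains the singular points.

In the remaining case, Lemma \ref{lem:dim2} or Lemma \ref{lem:dim1} provides $m$ points of $A$ that are independent on $V$. Take the components of the intersection of $V$ with the hypersurface given by Proposition \ref{prop:cut}. Their total degree is at most $D(\log R)^{d+4}$. This proves the claim.

Now start from the family $\{\C^d\}$, and apply the claim to every member that is neither a point nor an exceptional curve. One round turns a total degree $T$ into $O(T^3(\log R)^{d+4})$. After $d$ rounds only points and exceptional curves are left.
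\end{proof}

\section{Exceptional curves, divisors and the Diameter Theorem}\label{sec:space}

\subsection{Lie's correspondence}\label{sec:lie}

In this section and the next, $V$ is a real curve in $\C^3$. A statement holds at a \emph{generic} point of a curve if it holds outside a finite set. The correspondence that we use is classical, and \cite{Br} gives a modern account.

Fix a symplectic form $\omega$ on $\C^4$. The kernel of $\omega:\bigwedge^2\C^4\to\C$ has dimension five, and the wedge product is a nondegenerate symmetric form on it. We identify this kernel with $(\C^5,B)$. The null vectors are then the bivectors $e_1\wedge e_2$ with $\omega(e_1,e_2)=0$. So the points of the quadric are the \emph{isotropic lines} of $\P^3$, and two such lines meet exactly when the corresponding points are orthogonal for $B$. For $p=[v]\in\P^3$, let $v^\perp$ be the $\omega$-orthogonal complement of $v$, and $p^\perp$ the corresponding plane. Every isotropic line through $p$ lies in $p^\perp$.

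Each $x\in X$ now gives an isotropic line $\ell_x=\P(E_x)$, and the planes $E_x\subset\C^4$ form a vector bundle $E$ over $X$. In terms of local frames, and up to a nonvanishing factor,
\begin{equation}\label{eq:wedge}
Q(x,y)=e_1(x)\wedge e_2(x)\wedge e_1(y)\wedge e_2(y).
\end{equation}
We denote derivatives in a local coordinate by primes. Since $Q$ vanishes to order exactly two along the diagonal, $e_1,e_2,e_1',e_2'$ is a basis of $\C^4$ at a generic $x$. Consequently, at such a point,
\begin{equation}\label{eq:moves}
v'(x)\notin E_x\quad\mbox{for every local section $v$ of $E$ with $v(x)\neq0$}.
\end{equation}

For local sections $v,w$ of $E$ we have $\omega(v,w)=0$. It follows that $\omega(v,w')$ depends only on $v(x)$ and $w(x)$, and is symmetric in them. At a generic $x$ this form on $E_x$ is nondegenerate, because $e_1,e_2,e_1',e_2'$ is a basis. So $\ell_x$ has exactly two points $[v]$ with
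$$
\omega(v,v')=0.
$$
We call them the \emph{contact points} of $\ell_x$. By \eqref{eq:moves} they move with $x$. They sweep out a curve $\Gamma\subset\P^3$, which has one or two irreducible components. If it has two, then a generic $\ell_x$ has one contact point on each.

\begin{lemma}\label{lem:contact}
Assume that $\delta>2$. Let $[v(s)]$ be a local parametrization of a component of $\Gamma$ at a generic point. Then $v,v',v''$ is a basis of $v^\perp$, and $v'''\notin v^\perp$. In particular, no component of $\Gamma$ lies in a plane.
\end{lemma}

\begin{proof}
Suppose that the component is a line. It is then spanned by $v$ and $v'$, so it is isotropic, and it meets every $\ell_x$. This gives a nonzero null vector in $U^\perp$. On the other hand, $\xi(X)$ is not a plane section of the quadric, since $\delta>2$. So $\dim U^\perp\leq1$, and by Lemma \ref{lem:basic} there is no such vector.

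Hence $v,v',v''$ are generically independent. Differentiating $\omega(v,v')=0$ gives $\omega(v,v'')=0$, so these vectors span $v^\perp$. As $\omega$ does not vanish identically on a three-dimensional space, $\omega(v',v'')\neq0$. One more differentiation gives $\omega(v,v''')=-\omega(v',v'')\neq0$.
\end{proof}

\subsection{Exceptional curves in space}\label{sec:class}

\begin{lemma}\label{lem:meet}
Let $V$ be exceptional with $\delta>2$, and let $x\in X$ be generic. If $y\neq x$ and $\ell_y$ meets $\ell_x$, then the common point is a contact point of both lines, and $Q(x,\cdot)$ has a zero of order exactly two at $y$.
\end{lemma}

\begin{proof}
Since $x$ is generic, so is $y$, and $\ell_y\neq\ell_x$. Let $p=[v]$ be the common point, and choose the frames in \eqref{eq:wedge} so that $e_1(x)=e_1(y)=v$. Then $v,e_2(x),e_2(y)$ is a basis of $v^\perp$. As $V$ is exceptional, both partial derivatives of $Q$ vanish at $(x,y)$. The first of them is
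$$
e_1'(x)\wedge e_2(x)\wedge v\wedge e_2(y).
$$
Hence $e_1'(x)\in v^\perp$, which means that $p$ is a contact point of $\ell_x$. The same argument applies to $\ell_y$.

The point $p$ is a generic point of $\Gamma$. By \eqref{eq:moves}, a local parameter of $\Gamma$ at $p$ serves as a coordinate on $X$ both near $x$ and near $y$. In these coordinates the two families of lines are spanned by $v(s),a(s)$ and by $v(t),b(t)$, where $a,b\in v^\perp$. Neither line contains $v'$. By Lemma \ref{lem:contact}, we may thus normalize $a$ and $b$ to be congruent to $v''$ modulo $v$ and $v'$. Then $b'\equiv v'''$ modulo $v^\perp$.

Put $t=s+\tau$ and expand in $\tau$. A wedge product of four vectors of $v^\perp$ is zero, so
$$
v(s)\wedge a(s)\wedge v(t)\wedge b(t)=\tau^2\,v\wedge v''\wedge v'\wedge v'''+O(\tau^3).
$$
By Lemma \ref{lem:contact}, the coefficient of $\tau^2$ is not zero.
\end{proof}

\begin{theorem}\label{th:class}
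Every exceptional curve in $\C^3$ has genus zero, and $\delta\in\{2,6,10\}$.
\end{theorem}

\begin{proof}
If $\delta=2$, then $g=0$. Assume that $\delta>2$. For a component $\Gamma_i$ of $\Gamma$, let $\gamma_i$ be its degree. Let $\mu_i$ be the number of lines $\ell_x$ that have a given generic point of $\Gamma_i$ as a contact point.

We first count the zeros of $Q(x,\cdot)$ for a generic $x$. One of them is $x$. By Lemma \ref{lem:meet}, the others correspond to the remaining lines through the two contact points of $\ell_x$. All these zeros are double. If the contact points lie on $\Gamma_i$ and $\Gamma_j$, where possibly $i=j$, we obtain
\begin{equation}\label{eq:degree}
\delta=2+2(\mu_i-1)+2(\mu_j-1).
\end{equation}

Next we bound the genus. Let $\Pi\subset\P^3$ be a general plane. It contains no $\ell_x$, so $x\mapsto\ell_x\cap\Pi$ is a morphism $X\to\Pi$, given by linear forms in $\xi(x)$. A generic $\ell_x$ meets the other lines only on $\Gamma$, and $\Gamma\cap\Pi$ is finite. The morphism is therefore birational onto a plane curve of degree $\delta$.

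The plane $\Pi$ meets $\Gamma_i$ in $\gamma_i$ generic points. Through each such point $p$ the plane curve has $\mu_i$ branches. Each branch is parametrized by a local section $w$ of $E$. It is smooth by \eqref{eq:moves}. Since $\omega(w,w')=0$ at $p$, its tangent line there is $\Pi\cap p^\perp$. So any two of the branches are tangent to each other, and $p$ lowers the genus by at least $2\binom{\mu_i}{2}$. The genus formula for plane curves gives
\begin{equation}\label{eq:genus}
0\leq g\leq\frac{(\delta-1)(\delta-2)}{2}-\sum_i\gamma_i\mu_i(\mu_i-1).
\end{equation}

Finally, let $p$ be a generic point of $\Gamma_i$. Each of the $\mu_i$ lines through $p$ lies in $p^\perp$ and has a second contact point. These give $\mu_i$ distinct points of $\Gamma\cap p^\perp$ other than $p$. By Lemma \ref{lem:contact}, the plane $p^\perp$ contains no component of $\Gamma$ and meets $\Gamma_i$ with multiplicity three at $p$. We distinguish two cases.

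{\em Case 1.} The curve $\Gamma$ is irreducible. Dropping the index, we have $\delta=4\mu-2$ with $\mu\geq2$, and $\gamma\geq\mu+3$. Then \eqref{eq:genus} gives
$$
0\leq g\leq(\mu-1)\bigl(8\mu-6-\mu(\mu+3)\bigr)=-(\mu-1)(\mu-2)(\mu-3).
$$
Hence $\mu\in\{2,3\}$, $g=0$ and $\delta\in\{6,10\}$.

{\em Case 2.} The curve $\Gamma$ has two components, with $\mu_1\geq\mu_2$ say. Here $\delta=2(\mu_1+\mu_2)-2$, so $\mu_1\geq2$. Also $\gamma_1\geq\max(3,\mu_2)$ and $\gamma_2\geq\max(3,\mu_1)$. The right-hand side of \eqref{eq:genus} is therefore at most
$$
\begin{cases}
-(\mu_1+1)(\mu_1-1)&\mbox{if }\mu_2=1,\\
-(\mu_1-2)^2-2&\mbox{if }\mu_2=2,\\
(\mu_1+\mu_2-2)\bigl(1-(\mu_1-2)(\mu_2-2)\bigr)&\mbox{if }\mu_2\geq3.
\end{cases}
$$
This forces $\mu_1=\mu_2=3$, $g=0$ and $\delta=10$.
\end{proof}

Example \ref{ex:trefoil} shows that the values $\delta=2$ and $\delta=6$ occur. We do not need to know whether $\delta=10$ does.

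\subsection{Integer points on rational curves}\label{sec:count}

The \emph{places at infinity} of an affine curve are the points of its smooth projective model at which some coordinate has a pole. A rational curve with a single such place can carry many integer points, so we rule this case out first.

\begin{lemma}\label{lem:poly}
An exceptional curve $V\subset\C^d$ of genus zero with only one place at infinity is a line.
\end{lemma}

\begin{proof}
The curve is the image of a birational polynomial map $\gamma:\C\to\C^d$, of degree $k\geq1$ say. The leading coefficient $w$ of $\gamma$ gives the only point at infinity of $V$. This point is real, so $q(w)\neq0$.

For $a\in V$, the polynomial $q(\gamma(s)-a)$ has degree $2k$ and all its zeros have even order. It is thus the square of a polynomial $F_a(s)$, whose leading coefficient we take to be a fixed square root of $q(w)$. Let $a\neq a'$ be real points of $V$. Since $F_a^2-F_{a'}^2$ has degree at most $k$ and $F_a+F_{a'}$ has degree $k$, the difference $F_a-F_{a'}$ is constant. Evaluating at a point where $\gamma(s)=a'$ shows that this constant is $\pm|a-a'|$. Hence every real point $x$ of $V$ satisfies
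$$
\pm|x-a|\pm|x-a'|=|a-a'|
$$
for some choice of signs. All real points of $V$ thus lie on the line through $a$ and $a'$.
\end{proof}

Let $\tau(N)$ be the number of positive divisors of $N$. We use the classical bound $\tau(N)\leq N^{O(1/\log\log N)}$. The next lemma follows standard lines, but we need it uniformly in the curve and therefore give a proof.

\begin{lemma}\label{lem:rational}
Let $V\subset\C^d$ be an irreducible curve of genus zero and degree at most $D$, with at least two places at infinity. For large $H$, it contains at most $H^{C/\log\log H}$ points of $\Z^d\cap[-H,H]^d$. Here the constants depend only on $d$ and $D$.
\end{lemma}

\begin{proof}
There are at most $D^2$ singular points, so we count smooth points only. We may assume that there are at least $N=D^2+1$ of them, and we fix $N$ such points $a_1,\ldots,a_N$. By B\'ezout's inequality, no other irreducible curve of degree at most $D$ contains them.

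{\em Step 1: a parametrization of small height.} There is a unique birational parametrization of $V$ by $\P^1$ that sends $0,1,\infty$ to $a_1,a_2,a_3$. Write it as
$$
x_j=P_j(u,v)/P_0(u,v),\qquad j=1,\ldots,d,
$$
where $P_0,\ldots,P_d$ are binary forms of degree $e=\deg V$ with no common zero. Normalize them so that the first nonzero coefficient is $1$.

For given $e$, these coefficients are determined by $a_1,\ldots,a_N$ through first order conditions in the field $\C$ that involve no parameters. By elimination of quantifiers, a function defined in this way is piecewise rational over $\Q$, see \cite[Section 3.2]{Ma}. Each coefficient is therefore the value at $(a_1,\ldots,a_N)$ of one of finitely many rational functions over $\Q$, and the list of these functions depends only on $d$ and $D$. Clearing denominators, we may assume that the $P_j$ have integer coefficients of size at most $H^C$.

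The same reasoning applies to the parameter $(u:v)$ of a smooth point $a\in V$, viewed as a function of $(a_1,\ldots,a_N,a)$. So each of the points to be counted has a parameter $(u:v)$ with coprime integers $|u|,|v|\leq H^C$.

{\em Step 2: a divisibility condition.} For some integer $1\leq\lambda\leq dD+1$, the form $P=\sum_{j\geq1}\lambda^jP_j$ has no zero in common with $P_0$. The resultant $N_0$ of $P_0$ and $P$ is a nonzero integer of size at most $H^C$. Both $N_0u^{2e-1}$ and $N_0v^{2e-1}$ lie in the ideal $(P_0,P)$ of $\Z[u,v]$. At an integer point of $V$, the number $P_0(u,v)$ divides every $P_j(u,v)$. Hence it divides $N_0$.

{\em Step 3: counting.} The zeros of $P_0$ are the places at infinity, so there are at least two of them. Suppose first that $P_0$ has two non-proportional irreducible factors $G_1,G_2\in\Z[u,v]$. Their values divide $N_0$, and each pair of values is taken at no more than $D^2$ pairs $(u,v)$. This gives at most $4D^2\tau(|N_0|)^2$ points.

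Otherwise $P_0$ is a constant times a power of one irreducible form $G\in\Z[u,v]$ of degree $n\geq2$. We take $G$ primitive, so that its coefficients are at most $H^C$. Let $\alpha$ be its coefficient of $u^n$, and $\theta$ a root of $G(u,1)$. The number $\beta=\alpha(u-\theta v)$ determines $(u,v)$. It is an algebraic integer of $\Q(\theta)$ with norm $\alpha^{n-1}G(u,v)$. The ideal $(\beta)$ therefore divides $(\alpha^{n-1}N_0)$, which leaves at most $\tau(|\alpha^{n-1}N_0|)^n$ possibilities for it.

All conjugates of $\beta$ have modulus between $H^{-C}$ and $H^C$. Sort the $\beta$ into $O((\log H)^n)$ classes according to the dyadic ranges of these moduli. If two of them are in the same class and generate the same ideal, their ratio is an algebraic integer of degree at most $D$ whose conjugates have modulus at most $2$. There are only $O(1)$ such numbers. In both cases the divisor bound completes the proof.
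\end{proof}

To apply this to integer distance sets, suppose that $A$ spans $\R^d$ affinely. After a translation, $A$ contains $0$ and a basis $b_1,\ldots,b_d$. Since $2x\cdot b=|x|^2+|b|^2-|x-b|^2$, the invertible linear map
\begin{equation}\label{eq:coords}
x\mapsto(2x\cdot b_1,\ldots,2x\cdot b_d)
\end{equation}
sends $A$ into $\Z^d\cap[-2R^2,2R^2]^d$.

\begin{proposition}\label{prop:count}
Suppose that $A$ spans $\R^d$ affinely. An exceptional curve $V$ of genus zero with $\delta\leq10$ contains at most $R^{C/\log\log R}$ points of $A$.
\end{proposition}

\begin{proof}
If $V$ is not a line, it has at least two places at infinity by Lemma \ref{lem:poly}. We then apply Lemma \ref{lem:rational} to its image under \eqref{eq:coords}.

Let $V$ be a line with unit direction $w$, containing two points $a_0$ and $a_0+t_1w$ of $A$. Choose $p\in A\setminus V$, and set $n=|p-a_0|$ and $\beta=(p-a_0)\cdot w$. Each point of $A\cap V$ has the form $a_0+tw$ with $t\in\Z$, and its distance $k$ to $p$ satisfies $k^2=t^2-2t\beta+n^2$. Taking $t=t_1$ shows that $2t_1\beta\in\Z$. With $h=2|t_1|$ we obtain
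$$
\bigl(hk-h(t-\beta)\bigr)\bigl(hk+h(t-\beta)\bigr)=h^2(n^2-\beta^2).
$$
The right-hand side is a fixed positive integer, at most $4R^4$. The factors on the left are positive integers, and they determine $t$. The divisor bound finishes the proof.
\end{proof}

\subsection{The Sharp Diameter Theorem}\label{sec:main}

\begin{theorem}[Diameter Theorem]\label{th:main}
There is an absolute constant $C$ such that, for large $R$, every non-collinear integer distance set $A\subset\R^3$ of diameter at most $R$ satisfies
$$
|A|\leq R^{C/\log\log R}.
$$
\end{theorem}

\begin{proof}
We work in the affine span of $A$, which has dimension $d=2$ or $d=3$. By Theorem \ref{th:cover}, the set $A$ is covered by at most $(\log R)^C$ points and exceptional curves. An exceptional curve in $\C^2$ is also one in $\C^3$. So, by Theorem \ref{th:class}, each of these curves has genus zero and $\delta\leq10$. Proposition \ref{prop:count} now gives
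$$
|A|\leq(\log R)^CR^{C/\log\log R},
$$
and the first factor is absorbed by increasing $C$.
\end{proof}

The following construction, of the kind used in \cite{AE,HKM}, shows that the theorem is sharp.

\begin{example}\label{ex:sharp}
Let $N$ be the product of the first $j$ odd primes, so that $\log N=O(j\log j)$. For each of the $2^j$ divisors $u$ of $N$, take the point $\bigl(\frac12(N/u-u),0,0\bigr)$. Add the two points $\bigl(0,\sqrt{N-1/4},\pm\frac12\bigr)$. These two are at distance $1$ from each other, and at distance $\frac12(N/u+u)$ from the point attached to $u$. We obtain an integer distance set that spans $\R^3$, has $2^j+2$ points, and has diameter at most $N$.
\end{example}

\begin{corollary}
There are absolute constants $c,C>0$ such that, for all large $n$,
$$
n^{c\log\log n}\leq\Delta_3(n)\leq n^{C\log\log n}.
$$
\end{corollary}

\begin{proof}
For the upper bound, take $j=\lceil\log_2n\rceil$ in Example \ref{ex:sharp} and delete points from the axis until $n$ points remain. For the lower bound, let $R=\Delta_3(n)$, which tends to infinity with $n$. Theorem \ref{th:main} gives $\log R\geq c\log n\log\log R$. In particular $R\geq n$ for large $n$, and the bound follows.
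\end{proof}

In terms of exponentials, Theorem \ref{th:main} says that an orthonormal family $\{e^{i\pi a\cdot x}\}$ in $L^2(S^2)$, with non-collinear frequencies $|a|\leq R$, has at most $R^{C/\log\log R}$ elements.

\subsection{An extension to higher dimensions}\label{sec:high}

Only Sections \ref{sec:lie} and \ref{sec:class} are specific to dimension three. In general we have the following substitute for Theorem \ref{th:class}.

\begin{lemma}\label{lem:eight}
An exceptional curve in $\C^d$ with $\delta<8$ has genus zero.
\end{lemma}

\begin{proof}
Let $2Y$ be the divisor of $Q$. The restrictions of $\mathcal O(Y)$ to the curves $\{x\}\times X$ are square roots of $L$. There are finitely many of these, so all the restrictions are isomorphic to one bundle $M$, of degree $\delta/2$. By symmetry and the seesaw principle, $\mathcal O(Y)=M\boxtimes M$. Thus $Q=F^2$ for some $F\in H^0(M)\otimes H^0(M)$.

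The tensor $F$ is symmetric or antisymmetric. It vanishes to order exactly one along the diagonal, so it is antisymmetric and its rank is even. If the rank is two, then $F(x,y)=f_1(x)f_2(y)-f_2(x)f_1(y)$. By Lemma \ref{lem:basic}, the value $(f_1/f_2)(x)$ then determines $\xi(x)$, so $f_1/f_2$ has degree one and $g=0$. Otherwise $\dim H^0(M)\geq4>\deg M$, which also forces $g=0$.
\end{proof}

For the remaining curves we use a uniform form of the Bombieri-Pila bound, \cite[Theorem 3]{CCDN}. It states that an irreducible curve of degree $\delta$ in $\C^k$, defined over $\Q$, contains at most
\begin{equation}\label{eq:BP}
C_k\,\delta^3H^{1/\delta}(\log H+\delta)
\end{equation}
points of $\Z^k\cap[-H,H]^k$. A curve that is not defined over $\Q$ has at most $\delta^2$ rational points, since they also lie on a conjugate curve. So \eqref{eq:BP} holds for it as well.

\begin{theorem}\label{th:high}
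Every non-collinear integer distance set $A\subset\R^d$ of diameter at most $R$ satisfies
$$
|A|\leq R^{1/4}(\log R)^C.
$$
Consequently $\Delta_d(n)\geq n^4/(\log n)^C$ for large $n$.
\end{theorem}

\begin{proof}
We may assume that $A$ spans $\R^d$ affinely, and we cover it as in Theorem \ref{th:cover}. By Lemma \ref{lem:eight} and Proposition \ref{prop:count}, a curve of the cover with $\delta<8$ contains at most $R^{C/\log\log R}$ points of $A$.

Let $V$ be a curve of the cover with $8\leq\delta\leq(\log R)^C$. Append the coordinate $q(x)$ to the map \eqref{eq:coords}. The resulting map is injective and sends $V$ to a curve of degree $\delta$ in $\C^{d+1}$. It sends $A$ to integer points with coordinates of size at most $2R^2$. By \eqref{eq:BP}, the curve $V$ contains at most $R^{1/4}(\log R)^C$ points of $A$. Summing over the cover proves the first statement. The second follows by considering separately the cases $R\geq n^4$ and $R<n^4$.
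\end{proof}

We expect \eqref{eq:upper} to give the true order of $\Delta_d(n)$ in every dimension. By Theorem \ref{th:cover}, this is now a question about exceptional curves alone. For $d\geq4$ we have not been able either to exclude such curves of positive genus or to bound their integer points by $R^{o(1)}$.

\end{document}
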